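\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}

\begin{document}

\title[Quadratic counterexamples to the topological Tverberg conjecture]{Quadratic counterexamples to the topological Tverberg conjecture via universality of Tverberg points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tverberg's 1966 theorem says that every affine map from the simplex of dimension $(r-1)(d+1)$ to $\R^d$ sends points of $r$ pairwise disjoint faces to the same point. For continuous maps this remains true if $r$ is a prime power, and it fails in high dimensions for all other~$r$. The counterexamples can be approximated by polynomials, so the theorem breaks down at some finite degree. We show that this degree is two. For every $r$ that is not a prime power and all large $d$ there is a counterexample in which $d-1$ coordinates are affine and the last one is a convex quadratic function. With two quadratic coordinates, the number of vertices can exceed Tverberg's bound by any prescribed amount. The proof uses no Whitney trick. It rests on the fact that the Tverberg point of an affine map can be made to approximate arbitrary symmetric functions of the Tverberg partition.
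\end{abstract}

\maketitle

\section{Introduction}

Among any $(r-1)(d+1)+1$ points in $\R^d$ there are $r$ disjoint subsets whose convex hulls have a point in common. This is Tverberg's theorem~\cite{tverberg}. It can be read as a statement about maps of the $N$-simplex~$\Delta_N$. A continuous map $f\colon K\longrightarrow\R^d$ of a simplicial complex is an \emph{almost $r$-embedding} if $f(\sigma_1)\cap\dots\cap f(\sigma_r)=\emptyset$ for any $r$ pairwise disjoint faces $\sigma_1,\dots,\sigma_r$ of~$K$. Tverberg's theorem then says that no affine map $\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ is an almost $r$-embedding. In 1976 B\'ar\'any asked whether the same holds for continuous maps; see~\cite{survey} for the history of this \emph{topological Tverberg conjecture}.

The known results fall into three groups. \emph{First}, the conjecture is true if $r$ is a prime power. This is due to B\'ar\'any, Shlosman, and Sz\H{u}cs~\cite{bss} for primes and to \"Ozaydin~\cite{ozaydin} in general; see also Volovikov~\cite{volovikov}. \emph{Second}, it is false for every other~$r$. \"Ozaydin showed that the equivariant obstruction vanishes, and Mabillard and Wagner~\cite{mw} developed an $r$-fold Whitney trick that turns equivariant maps into almost $r$-embeddings. Frick~\cite{frick2015,bfz2019} combined their work with the constraint method~\cite{gromov,bfz2014} to obtain counterexamples. Avvakumov, Mabillard, Skopenkov, and Wagner~\cite{amsw} found counterexamples for all $d\ge 2r+1$, and Avvakumov, Karasev, and Skopenkov~\cite{aks} found them on much larger simplices. \emph{Third}, the affine theory goes well beyond Tverberg's theorem with no condition on~$r$. Frick~\cite{frick-affine} gave affine Tverberg-type results that have no continuous version. Avvakumov and Karasev~\cite{ak} recently extended Tverberg's theorem to affine maps of arbitrary polytopes and to facewise affine maps of simplicial balls.

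This leaves open how far from affine a counterexample has to be. Being an almost $r$-embedding is an open condition, so by the Stone--Weierstrass theorem there are polynomial counterexamples, with no control on the degree. The \emph{polynomial Tverberg problem} asks for the least degree of a counterexample, and in particular whether Tverberg's theorem holds for quadratic maps. The question is not ours. We recall it being raised by Sober\'on, although we have not located a printed source, and we know of no earlier result on any fixed degree greater than one.

We solve this problem for every~$r$. The theorem already fails in degree two, and a single non-affine coordinate is enough; see Theorem~\ref{thm:main}:

\begin{theorem*}
Let $r\ge2$ be an integer that is not a prime power. For all sufficiently large $d$ there is an almost $r$-embedding
$$f=(f_1,\dots,f_d)\colon\Delta_{(r-1)(d+1)}\longrightarrow\R^d$$
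such that $f_1,\dots,f_{d-1}$ are affine and $f_d$ is a sum of $2r-1$ squares of affine functions.
\end{theorem*}

By Tverberg's theorem, neither the degree nor the number of non-affine coordinates can be lowered. Extra vertices do not repair the failure either; see Theorem~\ref{thm:excess}:

\begin{theorem*}
Let $r\ge2$ be an integer that is not a prime power, and let $e\ge0$. For all sufficiently large $d$ there is an almost $r$-embedding $\Delta_{(r-1)(d+1)+e}\longrightarrow\R^d$ with $d-2$ affine and two convex quadratic coordinates.
\end{theorem*}

If the number of quadratic coordinates is not restricted, then $e$ can grow linearly with~$d$; see Corollary~\ref{cor:linear}. Our dimensions are large and we do not estimate them. In particular, we do not improve the known bounds on $d$ or on the size of the simplex for arbitrary continuous maps.

Both theorems come from a general way of realizing equivariant maps, which works for all~$r$ and has no codimension hypothesis. Write $K^{\times r}_\Delta$ for the \emph{deleted product} of~$K$, the space of $r$-tuples of points in pairwise disjoint faces. Write $\delta$ for the diagonal $\{(p,\dots,p)\}$ of $(\R^c)^r$. The symmetric group $S_r$ acts on both by permuting the entries. We prove the following; see Theorem~\ref{thm:realize}:

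\begin{theorem*}
If there is an $S_r$-equivariant map $K^{\times r}_\Delta\longrightarrow(\R^c)^r\setminus\delta$, then for all sufficiently large $M$ the join $K*\Delta_{(r-1)M-1}$ has an almost $r$-embedding in $\R^{M+c}$ with $M$ affine and $c$ convex quadratic coordinates.
\end{theorem*}

The published counterexamples known to us pass from equivariant maps to almost $r$-embeddings by the Whitney trick. We use affine geometry instead. Adding $r-1$ vertices and one coordinate is the standard step that raises the dimension in Tverberg's theorem; see de Longueville~\cite{delongueville}. We use this step as a gate that computes a maximum. A network of such gates makes the Tverberg point record, approximately, any prescribed symmetric function of the original $r$-tuple; see Theorem~\ref{thm:universal}. One multiplication per coordinate then recovers the equivariant map. The general idea of controlling Tverberg partitions through extra coordinates is that of the constraint method~\cite{gromov,bfz2014}. The last step in the proof of Theorem~\ref{thm:universal} follows Cybenko's duality argument for neural networks~\cite{cybenko}.

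Section~\ref{sec:positive} contains a result in the opposite direction: for every $r$, Tverberg's theorem holds for continuous maps that are affine on one facet.

\section{Quadratic counterexamples from continuous ones --- a short argument}
\label{sec:simple}

If one takes the known counterexamples for granted and allows many quadratic coordinates, then the polynomial Tverberg problem has a quick solution. We give it first, since it shows the mechanism in its simplest form. It adapts the familiar device of lowering the degree of a polynomial system by introducing a new variable for each monomial.

For a finite set $V$ we write $\R^V_+$ for the nonnegative orthant and $\Delta_V\subset\R^V_+$ for the standard simplex. For $x\in\R^V$ and $C\subset V$ we put $x(C)=\sum_{v\in C}x_v$. Points of $\Delta_V$ lie in pairwise disjoint faces precisely if their supports are pairwise disjoint. We will repeatedly use that among $r$ vectors with pairwise disjoint supports, one vanishes on any given set of $r-1$ coordinates.

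\begin{theorem}
\label{thm:simple}
Let $r\ge2$. If there is an almost $r$-embedding $\Delta_N\longrightarrow\R^d$, then for some $M$ there is an almost $r$-embedding $\Delta_{N+(r-1)M}\longrightarrow\R^{d+M}$ whose coordinates are polynomials of degree at most two.
\end{theorem}

\begin{proof}
Let $f\colon\Delta_B\longrightarrow\R^d$ be an almost $r$-embedding, where $|B|=N+1$, and put $\mu(x)=x(B)$. The deleted product is compact, so we may replace $f$ by a polynomial approximation. After multiplying its terms by powers of $\mu$, we may assume that all coordinates of $f$ are homogeneous of the same degree $t\ge2$.

Let $\M$ be the set of monomials of degree $2,\dots,t$ in the variables $x_v$, $v\in B$. For each $m\in\M$ add a set $C_m$ of $r-1$ new vertices, and add one further such set~$C_0$. Let $V$ be the resulting vertex set and $M=|\M|+1$. Put $w_m=x(C_m)$ for $m\in\M$, and $w_m=x_v$ for $m=x_v$. For each $m\in\M$ fix a factorization $m=x_vm'$, and define
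$$y_m=w_m-x_vw_{m'}.$$
Let $F$ be the linear map obtained from $f$ by replacing each monomial $m$ by~$w_m$. We claim that $(\mu,(y_m)_{m\in\M},F)\colon\Delta_V\longrightarrow\R^{d+M}$ is an almost $r$-embedding.

Suppose that $x^1,\dots,x^r$ have pairwise disjoint supports and the same image. One of them vanishes on~$C_m$, so the common value of $y_m$ is at most zero. One of them has $x_v=0$, so this value is also at least zero. By induction on the degree, $w_m(x^a)=m(x^a)$ for all $m$ and~$a$. If the common value of $\mu$ were zero, then all $r$ points would be supported on~$C_0$, which is impossible. So $\mu>0$. The points $x^a|_B/\mu$ lie in pairwise disjoint faces of~$\Delta_B$, and their images under $f$ all equal $\mu^{-t}F(x^1)$. This is a contradiction.
\end{proof}

This argument spends one quadratic coordinate on each multiplication, and it needs a counterexample as input. We remove both drawbacks in the next two sections. All intermediate computations will be done by affine coordinates, and the only topological input will be an equivariant map.

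\section{Approximating invariant functions via Tverberg points}
\label{sec:universal}

Fix $r\ge2$ and a finite set $B$ with $|B|\ge r$. Let $X=(\Delta_B)^{\times r}_\Delta$, whose points we write as $z=(z^1,\dots,z^r)$, and let $\mu(x)=x(B)$.

An \emph{extension of $B$ of length $M$} consists of the following data:
\begin{enumerate}[1.]
\item Pairwise disjoint sets $C_1,\dots,C_M$ of size $r-1$, disjoint from~$B$. We call them \emph{clusters} and put $V=B\cup C_1\cup\dots\cup C_M$.
\item For each $j$ a linear form $g_j$ on $\R^V$ that involves only the coordinates in $B\cup C_1\cup\dots\cup C_{j-1}$. We call it the \emph{input} of~$C_j$.
\end{enumerate}
The \emph{output} of $C_j$ is the linear form
$$y_j(x)=x(C_j)+g_j(x).$$
An \emph{output of the extension} is any linear combination of $\mu,y_1,\dots,y_M$.

A \emph{solution} is an $r$-tuple $x^1,\dots,x^r\in\R_+^V$ with pairwise disjoint supports such that $\mu(x^a)=1$ for all $a$ and $y_j(x^1)=\dots=y_j(x^r)$ for all~$j$. Every output takes a single value on a solution, and we denote this value by the same letter. The restrictions $z^a=x^a|_B$ form a point $z\in X$, the \emph{base} of the solution.

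\begin{lemma}
\label{lem:cluster}
Let $x^1,\dots,x^r\in\R^V_+$ have pairwise disjoint supports and the same value of~$y_j$. Then this value is $\max_a g_j(x^a)$. If the maximum is attained only at $a=a_0$, then each $x^a$ with $a\ne a_0$ has exactly one nonzero coordinate in~$C_j$, and this coordinate equals $y_j-g_j(x^a)$.
\end{lemma}

\begin{proof}
The numbers $x^a(C_j)=y_j-g_j(x^a)$ are nonnegative, and one of them is zero since $|C_j|=r-1$. If only one of them is zero, then $r-1$ pairwise disjoint supports meet~$C_j$, so each meets it in exactly one element.
\end{proof}

Many solutions share the same base, since we have no control over which vertex of a cluster goes to which~$x^a$. Nevertheless, outputs can be made to depend on the base in any way we like, up to a small error:

\begin{theorem}
\label{thm:universal}
Let $\varphi\colon X\longrightarrow\R$ be continuous and $S_r$-invariant, and let $\varepsilon>0$. Then there is an extension of $B$ with an output $\lambda$ such that $|\lambda-\varphi(z)|\le\varepsilon$ for every solution, where $z$ is its base.
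\end{theorem}

Let $\A$ be the set of continuous invariant functions $\varphi$ for which the conclusion holds for all $\varepsilon>0$. Finitely many extensions of $B$ can be \emph{concatenated} by taking the disjoint union of their clusters. A solution of the concatenation restricts to a solution of each of them, with the same base. Hence $\A$ is a linear subspace of $C(X/S_r)$, and it is closed in the uniform norm. We will exhibit enough elements of $\A$ to span a dense subspace.

Fix $v\in B$. Put $s(z)=\max_a z^a_v$ and $U_v=\{z\in X: s(z)>0\}$. For $z\in U_v$ let $b$ be the unique index with $z^b_v>0$. For a linear form $h$ on $\R^B$ define
$$t_h(z)=\max_{a\ne b}h(z^a)-h(z^b).$$
This is a continuous invariant function on~$U_v$. Since $t_{ch}=ct_h$ for $c\ge0$, every linear combination of such functions can be written as
\begin{equation}
\label{eq:T}
T=\alpha_1t_{h_1}+\dots+\alpha_kt_{h_k}\qquad\text{with }k\ge1\text{ and }\alpha_j\in\{1,-1\}.
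\end{equation}
For $\theta\in\R$, and with $u_+=\max(u,0)$, define
$$\psi_{T,\theta}=(T+\theta s)_+-T_+\ \text{ on }U_v,\qquad \psi_{T,\theta}=0\ \text{ on }X\setminus U_v.$$
We have $|\psi_{T,\theta}|\le|\theta|s$, so $\psi_{T,\theta}$ is continuous on~$X$. We say that $(h_1,\dots,h_k)$ is \emph{tied at $z$} if $h_j(z^a)=h_j(z^{a'})$ for some $j$ and some $a\ne a'$.

\begin{lemma}
\label{lem:gadget}
Let $T$ be as in~\eqref{eq:T}, let $\theta\in\R$ and $s_0>0$, and put $R=2(r-1)^k|\theta|$. There is an extension of $B$ with an output $\lambda$ such that every solution, with base~$z$, satisfies the following:
\begin{enumerate}[\rm(i)]
\item $|\lambda-\psi_{T,\theta}(z)|\le R\,s(z)$.
\item If $s(z)\ge s_0$ and $(h_1,\dots,h_k)$ is not tied at $z$, then $\lambda=\psi_{T,\theta}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be an upper bound for all $|h_j|$ on~$\Delta_B$, and choose $P$ with $Ps_0>2k\gamma+|\theta|$. The extension has three groups of clusters, in this order:
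\begin{enumerate}[1.]
\item One cluster with input~$x_v$. Call its output~$y_0$.
\item Clusters $C_1,\dots,C_k$, where $C_j$ has input $h_j-2^jPx_v$.
\item For every $\iota=(i_1,\dots,i_k)\in C_1\times\dots\times C_k$ two clusters, with inputs
$$G_\iota=\sum_{j=1}^k\alpha_j\,(x_{i_j}-2^jPx_v)\qquad\text{and}\qquad G_\iota+\theta x_v.$$
Call their outputs $y_\iota$ and~$y'_\iota$.
\end{enumerate}
Define
$$\kappa=\sum_{j:\,\alpha_j=-1}(r-2)(r-1)^{j-1}\qquad\text{and}\qquad\lambda=\sum_\iota(y'_\iota-y_\iota)-\kappa\theta y_0.$$
Note that $0\le\kappa\le(r-1)^k-1$.

Consider a solution with base~$z$, and write $s=s(z)$. By Lemma~\ref{lem:cluster} we have $y_0=s$ and $|y'_\iota-y_\iota|\le|\theta|s$ for each of the $(r-1)^k$ tuples~$\iota$. Together with $|\psi_{T,\theta}|\le|\theta|s$ this gives~(i).

Now assume the hypotheses of~(ii). For $a\ne b$ the input of $C_j$ takes the value $h_j(z^a)\ge-\gamma$ at~$x^a$, and these values are distinct. At $x^b$ it takes the value $h_j(z^b)-2^jPs<-\gamma$. So its maximum is attained exactly once, and not at~$b$. By Lemma~\ref{lem:cluster}, the vector $x^b$ has exactly one nonzero coordinate in~$C_j$, say at~$i_j^*$, and
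$$x^b_{i_j^*}=t_{h_j}(z)+2^jPs.$$
For $a\ne b$ we have $x^a_v=0$ and $x^a(C_j)\le2\gamma$. Therefore
\begin{equation}
\label{eq:others}
|G_\iota(x^a)|\le2k\gamma\qquad\text{for all }\iota\text{ and all }a\ne b.
\end{equation}

First let $\iota=\iota^*=(i_1^*,\dots,i_k^*)$. Then $G_\iota(x^b)=T(z)$. For $a\ne b$ we have $G_\iota(x^a)=0$, because $G_\iota$ only involves coordinates in the support of~$x^b$. Hence
$$y'_{\iota^*}-y_{\iota^*}=(T(z)+\theta s)_+-T(z)_+=\psi_{T,\theta}(z).$$

Next let $\iota\ne\iota^*$. Put $J=\{l: i_l\ne i_l^*\}$ and $j=\max J$. Then
$$G_\iota(x^b)=\sum_{l\notin J}\alpha_lt_{h_l}(z)-Ps\sum_{l\in J}\alpha_l2^l.$$
The first sum has absolute value at most~$2k\gamma$. The second sum has the sign of $\alpha_j$ and absolute value at least~$2$. By the choice of $P$ we obtain
$$-\alpha_jG_\iota(x^b)>2k\gamma+2|\theta|.$$
Compare this with~\eqref{eq:others}, recalling that $s\le1$. If $\alpha_j=1$, then neither $G_\iota$ nor $G_\iota+\theta x_v$ attains its maximum at~$b$, and so $y'_\iota-y_\iota=0$. If $\alpha_j=-1$, then both attain it at~$b$, and so $y'_\iota-y_\iota=\theta s$.

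Whatever $\iota^*$ is, exactly $(r-2)(r-1)^{j-1}$ tuples $\iota$ have $\max J=j$. So the tuples $\iota\ne\iota^*$ contribute $\kappa\theta s$ in total, and $\lambda=\psi_{T,\theta}(z)$.
\end{proof}

Ties cannot be avoided, but their effect can be averaged out:

\begin{lemma}
\label{lem:average}
Each function $\psi_{T,\theta}$ belongs to~$\A$.
\end{lemma}

\begin{proof}
Let $\eta,s_0>0$ and let $L\ge|B|$ be an integer. For each $j$ choose linear forms $h_j^1,\dots,h_j^L$ that differ from $h_j$ by at most $\eta$ on $\Delta_B$ and such that any $|B|$ of them are linearly independent. For $z\in X$ and $a\ne a'$ the vector $z^a-z^{a'}$ is nonzero, so at most $|B|-1$ of these $L$ forms vanish on it. Hence $(h_1^\ell,\dots,h_k^\ell)$ is tied at $z$ for at most $k\binom r2|B|$ indices~$\ell$.

Put $T^\ell=\sum_j\alpha_jt_{h_j^\ell}$, and let $\lambda^\ell$ be the output that Lemma~\ref{lem:gadget} provides for $T^\ell$, $\theta$, and~$s_0$. Concatenate these $L$ extensions and put $\lambda=\frac1L\sum_\ell\lambda^\ell$. We have $|T^\ell-T|\le2k\eta$, and the function $u\mapsto(u+\theta s)_+-u_+$ is $1$-Lipschitz. Thus $|\psi_{T^\ell,\theta}-\psi_{T,\theta}|\le2k\eta$.

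Consider a solution with base~$z$. If $s(z)<s_0$, apply part~(i) of Lemma~\ref{lem:gadget} to every~$\ell$. Otherwise apply~(i) to the tied indices and (ii) to the others. In both cases
$$|\lambda-\psi_{T,\theta}(z)|\le2k\eta+Rs_0+\frac{Rk\binom r2|B|}{L}.$$
Since $R$ does not depend on $\eta$, $s_0$, or~$L$, the right-hand side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $m$ be a finite signed Borel measure on the compact metric space $X/S_r$ that annihilates~$\A$. By the Hahn--Banach and Riesz theorems it suffices to show that $m=0$. The open sets $Y_v=U_v/S_r$, $v\in B$, cover $X/S_r$. So fix $v$, and let $m_v$ be the finite signed measure $s\cdot m$ on~$Y_v$. As $s>0$ on $Y_v$, it suffices to show that $m_v=0$.

On $U_v$ we have $\psi_{T,\theta}=s\cdot\big((u+\theta)_+-u_+\big)$ with $u=T/s$. Every compactly supported piecewise linear function $p$ on $\R$ is a linear combination of the functions $u\mapsto(u+\theta)_+-u_+$. By Lemma~\ref{lem:average} it follows that $\int p(T/s)\,dm_v=0$ for all such~$p$. Thus the pushforward of $m_v$ under $T/s$ is zero, for every linear combination $T$ of the functions~$t_h$. Consequently, for any $h_1,\dots,h_k$, the pushforward of $m_v$ under
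$$(t_{h_1}/s,\dots,t_{h_k}/s)\colon Y_v\longrightarrow\R^k$$
has vanishing Fourier transform, and so it is zero.

Let $h_1,h_2,\dots$ be a dense sequence of linear forms on~$\R^B$, and consider the continuous map $\tau=(t_{h_j}/s)_{j\ge1}\colon Y_v\longrightarrow\R^{\mathbb N}$. The measure $\tau_*m_v$ vanishes on cylinder sets, so it is zero.

We claim that $\tau$ is injective. The function $h\mapsto t_h(z)/s(z)$ is the support function of the convex hull of the points
$$\frac{z^a-z^b}{s(z)},\qquad a\ne b.$$
These points are linearly independent, so they are the vertices of their convex hull, and $\tau(z)$ determines them as a set. The positive and negative parts of such a point are $z^a/s(z)$ and $z^b/s(z)$, and the coordinates of either part sum to $1/s(z)$. Hence $\tau(z)$ determines the set $\{z^1,\dots,z^r\}$, which proves the claim.

For a compact set $Z\subset Y_v$ the image $\tau(Z)$ is compact, and $Z=\tau^{-1}(\tau(Z))$ by injectivity. So $m_v(Z)=0$. Finite Borel measures on the $\sigma$-compact metric space $Y_v$ are inner regular, and therefore $m_v=0$.
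\end{proof}

\section{Eliminating all but one nonlinear coordinate}
\label{sec:main}

We now multiply the outputs from Theorem~\ref{thm:universal} by the coordinates in~$B$. This turns invariant functions into equivariant ones.

\begin{theorem}
\label{thm:realize}
Let $r\ge2$ and $c\ge1$, and let $K$ be a simplicial complex on the vertex set~$B$, where $|B|\ge r$. Suppose that there is an $S_r$-equivariant map $\Phi\colon K^{\times r}_\Delta\longrightarrow(\R^c)^r\setminus\delta$. Then for all sufficiently large $M$ there is an almost $r$-embedding
$$(y_1,\dots,y_M,q_1,\dots,q_c)\colon K*\Delta_{(r-1)M-1}\longrightarrow\R^{M+c}$$
such that each $y_j$ is affine and each $q_i$ is a sum of $|B|$ squares of affine functions. Alternatively, each $q_i$ can be taken of the form $\sum_{v\in B}x_v\lambda_{i,v}$, where $x_v$ is the barycentric coordinate of $v$ and $\lambda_{i,v}$ is affine.
\end{theorem}

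Here ``affine'' means affine in the barycentric coordinates of the join.

\begin{proof}
We may assume that $K^{\times r}_\Delta$ is nonempty. Write $\Phi=(\Phi^1,\dots,\Phi^r)$ and $\Phi^a=(\Phi^a_1,\dots,\Phi^a_c)$. By compactness there is $\rho>0$ such that
\begin{equation}
\label{eq:gap}
\max_{i,a,a'}|\Phi^a_i(z)-\Phi^{a'}_i(z)|\ge\rho\qquad\text{for all }z\in K^{\times r}_\Delta.
\end{equation}
For $1\le i\le c$ and $v\in B$ define, using the Euclidean norm,
$$\varphi_{i,v}(z)=\sum_{a=1}^r\Phi^a_i(z)\,\frac{z^a_v}{\|z^a\|^2}.$$
These functions are continuous, and they are invariant because $\Phi$ is equivariant. The vectors $z^a$ are pairwise orthogonal, so
\begin{equation}
\label{eq:recover}
\sum_{v\in B}\varphi_{i,v}(z)\,z^a_v=\Phi^a_i(z).
\end{equation}
Extend each $\varphi_{i,v}$ to a continuous invariant function on $X$, by Tietze's theorem and averaging.

Put $\varepsilon=\rho/3$. By Theorem~\ref{thm:universal} and concatenation, there is one extension of $B$ with outputs $\lambda_{i,v}$ such that $|\lambda_{i,v}-\varphi_{i,v}(z)|\le\varepsilon$ on all solutions. Appending clusters with input zero, we may give it any sufficiently large length~$M$. Define quadratic forms on $\R^V$ by
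$$q_i(x)=\sum_{v\in B}\big(\lambda_{i,v}(x)+\varepsilon x_v\big)^2.$$

We first show that no solution with base $z\in K^{\times r}_\Delta$ equalizes all the~$q_i$. On a solution,
$$q_i(x^a)=\sum_{v\in B}\lambda_{i,v}^2+2\varepsilon\sum_{v\in B}\lambda_{i,v}z^a_v+\varepsilon^2\|z^a\|^2.$$
The first sum does not depend on~$a$. By~\eqref{eq:recover} and $z^a\in\Delta_B$, the second sum is within $\varepsilon$ of $\Phi^a_i(z)$. Also $0<\|z^a\|^2\le1$. Hence
$$\Big|\frac{q_i(x^a)-q_i(x^{a'})}{2\varepsilon}-\big(\Phi^a_i(z)-\Phi^{a'}_i(z)\big)\Big|\le2\varepsilon+\frac\varepsilon2<\rho.$$
By~\eqref{eq:gap} there are $i,a,a'$ with $q_i(x^a)\ne q_i(x^{a'})$. The same conclusion holds for the alternative choice $q_i=\sum_vx_v\lambda_{i,v}$, since then $|q_i(x^a)-\Phi^a_i(z)|\le\varepsilon$.

It remains to pass from the orthant to a simplex. Put $\nu_0=\mu$ and $\nu_j=y_j+P_j\nu_{j-1}$. By induction we can choose $P_j>0$ so large that $\nu_j$ has a positive coefficient at every element of $B\cup C_1\cup\dots\cup C_j$. Let $\nu=\nu_M$. Then $\{x\in\R^V_+:\nu(x)=1\}$ is a simplex, whose barycentric coordinates are positive multiples of the~$x_v$. Identify $K*\Delta_{(r-1)M-1}$ with the subcomplex of points whose support meets $B$ in a face of~$K$, possibly the empty one.

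Suppose that points $x^1,\dots,x^r$ of this complex have pairwise disjoint supports and the same values of all $y_j$ and~$q_i$. The coefficient of $\mu$ in $\nu$ is $P_1\cdots P_M\ne0$, so they also have the same value of~$\mu$. If this value were zero, then all $x^a$ would vanish on~$B$. Lemma~\ref{lem:cluster} would then show, by induction on~$j$, that $y_j=0$ and that all $x^a$ vanish on~$C_j$. This contradicts $\nu(x^a)=1$. So $\mu>0$, and $x^1/\mu,\dots,x^r/\mu$ is a solution with base in $K^{\times r}_\Delta$. It equalizes the homogeneous forms~$q_i$, which we have shown to be impossible.
\end{proof}

To apply this we need the following known results on equivariant maps.

\begin{theorem}
\label{thm:equivariant}
Let $r\ge2$ be an integer that is not a prime power, and let $Z$ be a finite complex with a free action of~$S_r$. There is an $S_r$-equivariant map $Z\longrightarrow(\R^c)^r\setminus\delta$ in each of the following cases:
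\begin{enumerate}[\rm(a)]
\item $c=1$ and $\dim Z=r-1$ {\rm(\"Ozaydin~\cite{ozaydin}; see also~\cite[Section~2]{aks})}.
\item $c=2$ {\rm(Avvakumov, Karasev, and Skopenkov~\cite[Theorem~2.2]{aks})}.
\item $c=1$ and $r$ is not twice a prime power {\rm(Avvakumov and Kudrya~\cite[Theorem~1.1]{kudrya})}.
\end{enumerate}
\end{theorem}

The main theorem only uses~(a), so we recall why it holds. The target $\R^r\setminus\delta$ is homotopy equivalent to $S^{r-2}$, and $r\ge6$. Hence the only obstruction is a class in the equivariant cohomology of $Z$ in degree $r-1$. No Sylow subgroup of $S_r$ is transitive, so each of them fixes a point of $\R^r\setminus\delta$. The class therefore restricts to zero on every Sylow subgroup, and it vanishes by transfer.

\begin{theorem}
\label{thm:main}
Let $r\ge2$ be an integer that is not a prime power. For all sufficiently large $d$ there is an almost $r$-embedding $f\colon\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ such that $f_1,\dots,f_{d-1}$ are affine and $f_d$ is a sum of $2r-1$ squares of affine functions.
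\end{theorem}

\begin{proof}
Let $K=\Delta_{2r-2}$. Its deleted product is a free $S_r$-complex of dimension $(2r-1)-r=r-1$. By Theorem~\ref{thm:equivariant}(a) we can apply Theorem~\ref{thm:realize} with $c=1$ and $M=d-1$. The join $K*\Delta_{(r-1)M-1}$ is a simplex of dimension $2r-2+(r-1)(d-1)=(r-1)(d+1)$.
\end{proof}

Together with Tverberg's theorem and its topological version for prime powers, this answers the polynomial Tverberg problem:

\begin{corollary}
Let $r\ge2$ and $t\ge1$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item For every $d$, no polynomial map $\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ of degree at most $t$ is an almost $r$-embedding.
\item Either $t=1$ or $r$ is a prime power.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} can be phrased in terms of convex hulls alone. For $r$ not a prime power and $d$ large, there are $(r-1)(d+1)+1$ points in $\R^{d-1}\times\R^{2r-1}$ such that no sphere $\{p\}\times\{u:\|u\|=\rho\}$ meets the convex hulls of $r$ pairwise disjoint subsets. If $r$ is a prime power, then such a sphere, possibly of radius zero, exists for every configuration.
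\end{remark}

Starting from a larger simplex gives counterexamples with more vertices:

\begin{theorem}
\label{thm:excess}
Let $r\ge2$ be an integer that is not a prime power, and let $e\ge0$. For all sufficiently large $d$ there is an almost $r$-embedding $\Delta_{(r-1)(d+1)+e}\longrightarrow\R^d$ with $d-2$ affine and two convex quadratic coordinates. If $r$ is not twice a prime power, then there is one with $d-1$ affine coordinates and one convex quadratic coordinate.
\end{theorem}

\begin{proof}
Let $c=2$ in the first case and $c=1$ in the second. Apply Theorem~\ref{thm:realize} to $K=\Delta_{(r-1)(c+1)+e}$ with $M=d-c$, using part (b) or~(c) of Theorem~\ref{thm:equivariant}.
\end{proof}

The join construction of Blagojevi\'c, Frick, and Ziegler~\cite[Lemma~5.2]{bfz2019} can be carried out without raising the degree. It yields an excess that is linear in the dimension.

\begin{corollary}
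\label{cor:linear}
Let $r\ge2$ be an integer that is not a prime power. There is an integer $m_0$ such that for every $d\ge m_0$ there is a quadratic almost $r$-embedding $\Delta_N\longrightarrow\R^d$ with
$$N=(r-1)(d+1)+\Big\lfloor\frac{d+1}{m_0}\Big\rfloor-1.$$
\end{corollary}

\begin{proof}
Call a map $\R^V_+\longrightarrow\R^m$ \emph{good} if it has the following three properties. Its coordinates are homogeneous of degree one or two. Its first coordinate is a linear form $\nu$ with positive coefficients. No $r$ nonzero vectors with pairwise disjoint supports have the same image. The restriction of a good map to $\{\nu=1\}$ is a quadratic almost $r$-embedding $\Delta_{|V|-1}\longrightarrow\R^{m-1}$.

The map $(\nu,y_1,\dots,y_M,q_1)$ constructed for Theorem~\ref{thm:main} is good, with $m=m_0:=M+2$ and $|V|=(r-1)m_0+1$. The map $x\mapsto x(C)$ with $|C|=r-1$ is good, with $m=1$. A product of good maps becomes good when its first coordinate is replaced by the sum of the forms $\nu$ of all factors. Indeed, if $r$ nonzero vectors have the same image, then the form $\nu$ of some factor takes the same positive value on all of them, and their components in this factor contradict its goodness. Now take $k=\lfloor(d+1)/m_0\rfloor$ factors of the first kind and $d+1-km_0$ factors of the second kind.
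\end{proof}

\section{A positive result via mapping degree}
\label{sec:positive}

If we use the alternative form of $q_1$ in Theorem~\ref{thm:realize}, then the counterexample of Theorem~\ref{thm:main} is affine on a face of codimension $2r-1$, namely the face spanned by the clusters. We show that codimension one is impossible. The argument is a topological variant of Sarkaria's proof of Tverberg's theorem~\cite{sarkaria} from B\'ar\'any's colorful Carath\'eodory theorem~\cite{barany}. For other topological approaches to the affine theorem see Blagojevi\'c~\cite{blagojevic} and Avvakumov and Karasev~\cite{ak}. We have not seen the statement below in print, but it may be implicit in these works.

\begin{theorem}
\label{thm:facet}
Let $r\ge2$, $d\ge1$, and $N=(r-1)(d+1)$. A continuous map $f\colon\Delta_N\longrightarrow\R^d$ that is affine on some facet is not an almost $r$-embedding.
\end{theorem}

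\begin{proof}
Let the vertices be $1,\dots,N+1$, with $f$ affine on the facet opposite to $N+1$. Define $F\colon\R_+^{N+1}\longrightarrow\R^{d+1}$ by $F(tx)=(t,tf(x))$ for $x\in\Delta_N$ and $t\ge0$. Let $J$ be the space of $r$-tuples $(x^1,\dots,x^r)$ in $\R^{N+1}_+$ with pairwise disjoint supports and total coordinate sum one. It is the join of $N+1$ discrete sets of size~$r$, where the vertex $(v,a)$ is the tuple in which $x^a$ is the $v$th unit vector. Let $J'\subset J$ be the join of the first $N$ of these sets.

Let $W\subset(\R^{d+1})^r$ be the orthogonal complement of the diagonal, so that $\dim W=N$. Let $\Psi\colon J\longrightarrow W$ be the orthogonal projection of $(F(x^1),\dots,F(x^r))$. Suppose that $f$ is an almost $r$-embedding. Then $\Psi$ has no zero, so $\|\Psi\|\ge\varepsilon$ for some $\varepsilon>0$. Let $R=\max\|\Psi\|$. The map $\Psi$ is affine on the faces of~$J'$, and $\sum_a\Psi(v,a)=0$ for every~$v$.

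Triangulate the unit sphere $S$ of $W$ by simplices of diameter less than $\varepsilon/R$. For a simplex $\sigma$ let $J_\sigma\subset J'$ be the subcomplex induced by the vertices $(v,a)$ with $\langle u,\Psi(v,a)\rangle\ge0$ for some $u\in\sigma$. For every $v\le N$ there is such a vertex. So $J_\sigma$ is a join of $N$ nonempty discrete sets, and it is $(N-2)$-connected. Moreover, $J_{\sigma'}\subset J_\sigma$ whenever $\sigma'\subset\sigma$. Since $\dim S=N-1$, induction over the skeleta gives a map $g\colon S\longrightarrow J'$ with $g(\sigma)\subset J_\sigma$ for all~$\sigma$.

For $u\in\sigma$ every vertex $w$ of $J_\sigma$ satisfies $\langle u,\Psi(w)\rangle>-\varepsilon$. Hence $\langle u,\Psi(g(u))\rangle>-\varepsilon\ge-\|\Psi(g(u))\|$, and $\Psi(g(u))$ is not a negative multiple of~$u$. It follows that $\Psi\circ g$ is homotopic in $W\setminus\{0\}$ to the inclusion of~$S$. But $J$ contains the cone over $J'$ with apex $(N+1,1)$, so $\Psi\circ g$ is null-homotopic in $W\setminus\{0\}$. This is a contradiction.
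\end{proof}

Similarly, the coordinate $f_d$ in Theorem~\ref{thm:main} cannot be the square of a single affine function~$\ell$, as one sees by applying Tverberg's theorem to $(f_1,\dots,f_{d-1},\ell)$. We do not know the exact threshold in either case.

\begin{question}
Let $r$ not be a prime power. What is the least number of squares that suffices in Theorem~\ref{thm:main}? What is the least codimension of a face on which an almost $r$-embedding $\Delta_{(r-1)(d+1)}\longrightarrow\R^d$ can be affine, for large~$d$? Both numbers lie between $2$ and $2r-1$.
\end{question}

\end{document}
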